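# Attractors without Inertial Manifolds: An Abstract Result and an Application to the Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The invariant measures of a dissipative semigroup are carried by its global attractor. To study them with finite-dimensional smooth ergodic theory, one would like this attractor to lie in a finite-dimensional manifold. We show that this can fail for the autonomous two-dimensional Navier–Stokes equations.

We construct a smooth infinite planar channel and a smooth, compactly supported, time-independent force such that, with prescribed flux and free boundary conditions, the global attractor has finite box-counting dimension but infinite Assouad dimension. The attractor therefore admits no bi-Lipschitz embedding into any $\mathbb R^N$, and the equations have no inertial manifold.

The proof combines an elementary criterion for non-compact semigroups with the construction of a connecting orbit whose perturbations leave a travelling wake. The inertial manifold problem for bounded planar domains and the flat torus is not settled here.

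## 1 Introduction

Chekroun and Glatt-Holtz [CGH], building on [FMRT], showed that generalized time averages of any continuous semigroup with a global attractor $\mathcal A$ are represented by invariant measures on $\mathcal A$. No compactness of the semigroup is needed, and the Navier–Stokes equations on unbounded domains are among their motivating examples. They also note an obstacle to saying more about these measures: an infinite-dimensional phase space has no Lebesgue measure to compare them with. The classical hope for removing this obstacle is that the long-time dynamics takes place on a finite-dimensional manifold.

Two approaches to such a reduction have been developed. The first is the theory of *inertial manifolds* of Foias, Sell and Temam [FST]. These are finite-dimensional Lipschitz manifolds which contain $\mathcal A$, are positively invariant, and attract exponentially. Their existence for the two-dimensional Navier–Stokes equations is a long-standing problem; see [Ze]. It was recently established on the sphere [IKX].

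The second approach asks only for an embedding of $\mathcal A$ into $\mathbb R^N$. Finite box-counting dimension gives a linear embedding with Hölder inverse [HK], and this dimension is known to be finite even in unbounded channels [Ab, Ba, Ros]. The stronger embedding results in [OR, PRS] require $\mathcal A-\mathcal A$ to have finite *Assouad* dimension. No general method for bounding the Assouad dimension of attractors is known [PR, Rob].

Obstructions to inertial manifolds have been found for other equations [MSS, Rom, KZ]. The work closest to ours is that of Eden, Kalantarov and Zelik [EKZ]. They prevent embeddings by placing almost orthogonal sequences in an attractor, and we borrow this idea. Their examples are abstract parabolic equations whose nonlinearity is designed for the purpose. Here the nonlinearity is fixed, and only the domain and the data may be chosen.

Our main result, Theorem 2.2, gives a channel and a steady force with the following property. For every small $r$, a ball of radius $2r$ contains at least
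$$\kappa\,\bigl(\log(1/r)\bigr)^{1/3}$$
points of the Navier–Stokes attractor at mutual distance at least $r/6$. Thus no finite-dimensional Lipschitz manifold contains the attractor, whether or not it is a graph, invariant, or attracting. To our knowledge this is the first such example for the Navier–Stokes equations.

The mechanism is as follows. Two small cavities, mirror images of each other, are attached to a straight channel. In each cavity the flow can pass from an unstable steady state to a stable one. If the two transitions are simultaneous, the flow remains symmetric and converges quickly. A small delay between them excites a more slowly decaying mode of the channel, which is carried downstream as a wave packet. By varying both the delay and the time of observation, we obtain many states on the attractor whose packets have the same size but lie in different places.

The result has limits. The argument uses the unbounded outlet, the nonzero flux and the free boundary condition, and it does not decide the problem for bounded domains or for no-slip walls. It also concerns the attractor as a whole rather than the support of a particular invariant measure.

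Section 2 fixes notation and states the results. The abstract criterion is proved in Section 3 and applied in Section 4. A bifurcation lemma is proved in the Appendix.

## 2 Notation, preliminaries and statement of the main results

Let $N(K,r)$ be the least number of balls of radius $r$ needed to cover a compact metric space $K$. The box-counting dimension of $K$ is $\limsup_{r\to0}\log N(K,r)/\log(1/r)$. Its Assouad dimension is the infimum of those $d$ for which
$$N(K\cap B(x,R),r)\le C(R/r)^d\qquad (x\in K,\ 0<r<R).$$
Finiteness of the Assouad dimension is preserved by bi-Lipschitz maps, subsets and finite unions [Rob]. It therefore holds for every compact subset of a finite-dimensional Lipschitz manifold. By the latter we mean any set which is locally bi-Lipschitz homeomorphic to a subset of $\mathbb R^N$.

We use two known results. The first is [CGH, Proposition 2.1]. The second is Mañé's theorem [Ma], in the form proved in [CLR].

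**Proposition 2.1.** *Let $S(t)$ be a continuous semigroup on a Banach space, with a bounded absorbing set.*

1. *Suppose $S(t)=S_1(t)+S_2(t)$, where $S_1(t)\to0$ uniformly on bounded sets as $t\to\infty$ and each $S_2(t)$ maps bounded sets to precompact sets. Then $S(t)$ has a global attractor $\mathcal A$.*
2. *Suppose also that, for some $T>0$, the map $S(T)$ is $C^1$ and each $DS(T)(x)$, $x\in\mathcal A$, is the sum of a compact operator and an operator of norm at most $1/8$. Then $\mathcal A$ has finite box-counting dimension.*

For the abstract result, let $(X,\|\cdot\|)$ be a Banach space and let $|\cdot|\le C\|\cdot\|$ be a second norm, possibly the same one. We call a continuous semigroup *smooth* if each $S(t)$ is $C^2$, with first and second derivatives bounded on bounded subsets of $[0,\infty)\times X$.

**Theorem 2.1.** *Let $S(t)$ be a smooth semigroup on $X$ with global attractor $\mathcal A$. Let $p$ be an equilibrium such that $DS(1)(p)$ has spectral radius less than one. Let $\Gamma:(-1,1)\to\mathcal A$ be a $C^2$ curve in $X$, and put*
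$$\gamma(t)=S(t)\Gamma(0),\qquad w(t)=DS(t)(\Gamma(0))\,\Gamma'(0).$$
*Suppose that there are $0<2\lambda<\beta$, $0<a<1$ and $\delta>0$ such that:*

1. *$\|\gamma(t)-p\|\le Ce^{-\beta t}$ for $t\geq0$;*
2. *$|w(t)|\ge e^{-\lambda t}$ for all large $t$;*
3. *for all large $T$ and all $t,t'\in[T,2T]$ with $|t-t'|\ge T^a$,*
$$\left|\frac{w(t)}{|w(t)|}-\frac{w(t')}{|w(t')|}\right|\ge\delta .$$

*Then there is $\kappa>0$ such that, for all small $r$, the set $\{x\in\mathcal A:|x-p|\le2r\}$ contains at least $\kappa(\log(1/r))^{1-a}$ points at mutual $|\cdot|$-distance at least $\delta r/2$. In particular $(\mathcal A,|\cdot|)$ has infinite Assouad dimension.*

Let $\Pi=\mathbb R\times(-\pi/2,\pi/2)$. A *channel* is a smooth simply connected domain $\Omega\subset\mathbb R\times(-2,2)$ which coincides with $\Pi$ for $|x|\ge1/2$. For $c>0$ consider
$$
\begin{gathered}
\partial_tU+U\cdot\nabla U+\nabla P=\Delta U+f,\qquad \nabla\cdot U=0,\\
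U\cdot n=0,\quad \operatorname{curl}U=0\ \text{ on }\partial\Omega,\qquad U-(c,0)\in L^2(\Omega).
\end{gathered}\tag{2.1}
$$
These are the free boundary conditions of [Li], and the flux is $\pi c$.

Write $\nabla^\perp=(\partial_y,-\partial_x)$ and $\{\psi,\omega\}=\nabla^\perp\psi\cdot\nabla\omega$. Let $A=-\Delta$ with Dirichlet conditions, and put $B(v,w)=\{A^{-1}v,w\}$. Let $Y$ be the bounded harmonic function equal to $\pm\pi/2$ on the upper and lower walls. Then $U=\nabla^\perp(cY+A^{-1}\omega)$, where $\omega=\operatorname{curl}U$, and (2.1) is equivalent to
$$\partial_t\omega+A\omega+\{cY,\omega\}+B(\omega,\omega)=g,\qquad g=\operatorname{curl}f. \tag{2.2}$$
The phase space is $H=L^2(\Omega)$ with norm $\|\cdot\|$, and $V=H^1_0(\Omega)$. The *energy norm* $\|A^{-1/2}(\omega-\omega')\|$ equals the $L^2$ distance between the corresponding velocities.

**Theorem 2.2.** *For every sufficiently large $c$ there exist a channel $\Omega$ and a time-independent force $f\in C_c^\infty(\Omega;\mathbb R^2)$ with the following properties.*

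1. *Equation (2.2) has a global attractor $\mathcal A$ of finite box-counting dimension.*
2. *There are a steady state $p$ and $\kappa>0$ such that, for all small $r$, the ball of radius $2r$ about $p$ contains at least $\kappa(\log(1/r))^{1/3}$ points of $\mathcal A$ at mutual distance at least $r/6$. This holds both in the norm of $H$ and in the energy norm.*

*Consequently, in either norm, $\mathcal A$ has infinite Assouad dimension and lies in no finite-dimensional Lipschitz manifold. In particular (2.1) has no inertial manifold.*

**Remark 2.1.**

(i) No finite family of Lipschitz observables, linear or nonlinear, determines the points of $\mathcal A$ with a Lipschitz inverse. A Hölder inverse is available by part 1 and [HK].

(ii) The set $\mathcal A-\mathcal A$ contains a translate of $\mathcal A$. Hence the dimension hypothesis of [OR, PRS] fails as well.

## 3 Proof of the abstract result

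We first check that the linearization along $\gamma$ is accurate uniformly in time.

**Lemma 3.1.** *Under the hypotheses of Theorem 2.1 there are $s_0,C>0$ such that*
$$\|S(t)\Gamma(s)-\gamma(t)-s\,w(t)\|\le Cs^2\qquad(t\ge0,\ |s|\le s_0).$$

*Proof.* Choose $t_0$ with $\|DS(t_0)(p)\|\le1/4$, and a ball about $p$ on which $\|DS(t_0)\|\le1/2$. The map $S(t_0)$ sends this ball into itself. By hypothesis 1, the ball contains $S(t_1)\Gamma(s)$ for some $t_1$ and all small $s$. The curves $x_n(s)=S(t_1+nt_0)\Gamma(s)$ satisfy
$$\|x_{n+1}'\|\le\tfrac12\|x_n'\|,\qquad \|x_{n+1}''\|\le\tfrac12\|x_n''\|+C\|x_n'\|^2 .$$
Their first two derivatives are thus bounded independently of $n$. Smoothness of the semigroup extends this bound to all times, and Taylor's formula applies. ∎

### Proof of Theorem 2.1

Choose $\beta'\in(2\lambda,\beta)$ and $\varrho\in(0,1)$ with $2\lambda(1+\varrho)<\beta'$. Given a small $r$, define $T$ by $r=e^{-\beta'T}$. For integers $0\le j\le\varrho T^{1-a}$ put
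$$t_j=T+jT^a,\qquad s_j=r/|w(t_j)|,\qquad x_j=S(t_j)\Gamma(s_j).$$
Hypothesis 2 gives $s_j^2\le r^2e^{2\lambda(1+\varrho)T}=o(r)$, and hypothesis 1 gives $\|\gamma(t_j)-p\|=o(r)$. By Lemma 3.1,
$$x_j=p+r\,\frac{w(t_j)}{|w(t_j)|}+o(r)$$
uniformly in $j$. The points $x_j$ belong to $\mathcal A$ by invariance, and hypothesis 3 separates them. Their number tends to infinity while the ratio of radius to separation stays fixed, so the Assouad dimension is infinite. ∎

## 4 Application to flow in a channel with two cavities

### 4.1 Functional setting and the global attractor

For any open set $\Omega\subset\mathbb R\times(-2,2)$ we have $A\ge1/2$. By comparison with the strip, the Green function satisfies
$$0\le\mathcal G(z,z')\le C\bigl(1+\bigl|\log|z-z'|\bigr|\bigr)e^{-|x-x'|/2},\qquad z=(x,y). \tag{4.1}$$
In particular $\|A^{-1}w\|_\infty\le C\|w\|$. We use the weak form
$$\langle\{\psi,\omega\},\varphi\rangle=\int\psi\{\omega,\varphi\},\qquad \Bigl|\int\psi\{\omega,\varphi\}\Bigr|\le\|\psi\|_\infty\|\nabla\omega\|\|\nabla\varphi\|, \tag{4.2}$$
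which vanishes when $\varphi=\omega$. None of these constants depends on $\Omega$.

The Galerkin method and (4.2) give a unique solution of (2.2) in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$, with
$$\|\omega(t)\|\le e^{-t/2}\|\omega(0)\|+2\|g\|. \tag{4.3}$$
The implicit function theorem and the same energy estimates show that the semigroup $S(t)$ is smooth. Its derivative solves $\partial_tw+L_{\omega(t)}w=0$, where
$$L_\omega w=Aw+\{cY,w\}+B(\omega,w)+B(w,\omega).$$

**Proposition 4.1.** *For every channel and every $g\in C_c^\infty(\Omega)$, equation (2.2) has a global attractor of finite box-counting dimension.*

*Proof.* Let $U$ be the velocity of a solution $\omega$. Split $\omega=\omega_1+\omega_2$, where
$$(\partial_t+A+U\cdot\nabla)\omega_1=0,\qquad(\partial_t+A+U\cdot\nabla)\omega_2=g,\qquad\omega_2(0)=0.$$
Then $\|\omega_1(t)\|\le e^{-t/2}\|\omega(0)\|$. Test the second equation with $A\omega_2$ and with $(1+x^2)\omega_2$, using $\|U\|_\infty\le C(1+\|\nabla\omega\|)$. For fixed $t$ and bounded data, this bounds $\|\nabla\omega_2(t)\|$ and $\|x\omega_2(t)\|$. These bounds give precompactness, so Proposition 2.1(1) applies.

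Split a linearized solution $w=w_1+w_2$ in the same way, with source $-B(w,\omega)$ in place of $g$. The $V'$ norm of this source is at most $\|(A^{-1}w)\nabla\omega\|$. If a sequence of data $w(0)$ tends weakly to zero, then $A^{-1}w$ tends to zero pointwise and boundedly. The source then tends to zero in $L^2(0,T;V')$, and $w_2(T)\to0$ in $H$. Thus $w(0)\mapsto w_2(T)$ is compact, and Proposition 2.1(2) applies once $e^{-T/2}\le1/8$. ∎

### 4.2 A connecting orbit in a rectangle

In this subsection the domain is $D=(0,\pi/\sqrt2)\times(0,\pi/\sqrt3)$ and the term $\{cY,\cdot\}$ is absent. Put $F(\omega)=A\omega+B(\omega,\omega)$. The usual $L^r$ elliptic estimates hold on $D$, by odd reflection.

**Proposition 4.2.** *There is $q\in C_c^\infty(D)$ such that the equation $\partial_t\omega+F(\omega)=F(q)$ has the following properties.*

1. *The operator $L_q$ has an algebraically simple negative eigenvalue, and the rest of its spectrum lies in $\{\operatorname{Re}\lambda>0\}$. A corresponding eigenfunction $e$ satisfies $\partial_ye(z_0)>0$ at an interior point $z_0$ of the bottom side.*
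2. *Some solution converges to $q$ as $t\to-\infty$ and to a steady state $p$ as $t\to+\infty$. The spectrum of $L_p$ lies in $\{\operatorname{Re}\lambda>0\}$.*

*Proof.* **Step 1: A neutral steady state.** The eigenvalues of $A$ are $2j^2+3k^2$, beginning with $5,11,14$. Let $\phi_1,\phi_2$ be the first two normalized eigenfunctions. For $q_R=11R\phi_2$ we have $F(q_R)=121R\phi_2$ and
$$L_{q_R}=A+RJK,\qquad J=\{\phi_2,\cdot\},\qquad K=I-11A^{-1}.$$
The operator $J$ is skew-symmetric and takes values in $\phi_2^\perp$.

We claim that $L_{q_R}$ has at most one eigenvalue in $\{\operatorname{Re}\lambda<11\}$, counted with algebraic multiplicity. The argument is an index count for the classical energy–enstrophy form; compare [LZ]. If $w'=(11-L_{q_R})w$, then
$$\frac d{dt}\langle Kw,w\rangle=-2\|A^{-1/2}(A-11)w\|^2 .$$
Take $w(0)$ in the sum of the generalized eigenspaces in question. Then $w(t)\to0$ as $t\to-\infty$, so $\langle Kw(0),w(0)\rangle\le0$. Equality forces $w(t)$ to be a multiple of $\phi_2$ for $t\le0$. In that case $w$ is constant, hence zero. The form is therefore negative definite on this sum. Since $K$ has exactly one negative direction, the claim follows.

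We next find $R$ for which zero is an eigenvalue. On $\phi_2^\perp$ write
$$AK^{-1}=M-\tfrac{55}6\langle\cdot,\phi_1\rangle\phi_1,$$
where $M\phi_1=5\phi_1$ and $M=A^2(A-11)^{-1}$ on $\{\phi_1,\phi_2\}^\perp$. Note that $M\ge A$. Let
$$\zeta_R=(M+RJ)^{-1}\phi_1,\qquad \mu(R)=\tfrac{55}6\langle\zeta_R,\phi_1\rangle .$$
Then
$$L_{q_R}K^{-1}\zeta_R=(1-\mu(R))\phi_1. \tag{4.4}$$
The operator $\mathcal T=M^{-1/2}JM^{-1/2}$ is bounded and skew-symmetric. With $v=M^{-1/2}\phi_1$,
$$\mu(R)=\tfrac{55}6\bigl\langle(I+R^2\mathcal T^*\mathcal T)^{-1}v,v\bigr\rangle .$$
Thus $\mu$ is even, $\mu(0)=11/6$, and $\mu'<0$ on $(0,\infty)$ unless $\mu$ is constant. Projecting $v$ onto $\ker\mathcal T$ shows that $\mu(\infty)=\frac{55}6\langle\zeta,\phi_1\rangle$ for some $\zeta\in V$ with
$$J\zeta=0,\qquad\|\nabla\zeta\|^2\le\langle M\zeta,\zeta\rangle=\langle\zeta,\phi_1\rangle .$$
Large drifts select first integrals in the same way in [BHN].

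The nodal line of $\phi_2$ divides $D$ into two rectangles. In each of them the level curves of $\phi_2$ are connected, so $\zeta$ is a function of $\phi_2$. Hence $\zeta$ is symmetric about the vertical midline of each rectangle. Its trace on the nodal line then equals its trace on the opposite wall, which is zero. Both rectangles have first eigenvalue $11$, so $11\|\zeta\|^2\le\|\nabla\zeta\|^2\le\|\zeta\|$. This gives $\mu(\infty)\le5/6$.

There is therefore $R_*>0$ with $\mu(R_*)=1$ and $\mu'(R_*)<0$. Put $q_*=q_{R_*}$ and $g_*=F(q_*)$. Zero is an algebraically simple eigenvalue of $L_{q_*}$, and all other eigenvalues have real part at least $11$. The null vectors of $L_{q_*}$ and its adjoint are $K^{-1}\zeta_{R_*}$ and $\zeta_{-R_*}$. Neither is orthogonal to $\phi_1$. Let $e_*$ be the first one, normalized by $\langle e_*,\phi_1\rangle=1$.

**Step 2: A pair of connected steady states.** By the implicit function theorem, the system
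$$F(\omega)=g+h\phi_1,\qquad\langle\omega,\phi_1\rangle=s \tag{4.5}$$
defines smooth functions $\omega(s,g)\in D(A)$ and $h(s,g)\in\mathbb R$ for $(s,g)$ near $(0,g_*)$ in $\mathbb R\times H$. Steady states near $q_*$ correspond to zeros of $h(\cdot,g)$, and nondegenerate steady states correspond to simple zeros.

By Lemma A.1 in the Appendix, there are arbitrarily small $\delta$ and $\|g-g_*\|$ for which $h(\cdot,g)$ is not monotone on $[-\delta,\delta]$. By Sard's theorem it takes some regular value $t$ at least twice. Since $h(s,g+t\phi_1)=h(s,g)-t$, we may assume that this value is zero.

For $g$ near $g_*$, all nearby steady states lie on a one-dimensional attracting center manifold [He, Chapter 6]. Two adjacent nondegenerate zeros of the scalar vector field on this manifold have opposite stability and are joined by an orbit. We obtain $q\in D(A)$, arbitrarily close to $q_*$, which satisfies property 2 and the spectral assertion in property 1.

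In terms of $v=\omega-q$, the equation is $\partial_tv+L_qv+B(v,v)=0$. Hyperbolic equilibria and their local unstable manifolds depend continuously on $q\in W_0^{1,4}(D)$. The properties just obtained therefore hold on an open set $\mathcal O\subset W_0^{1,4}(D)$ which accumulates at $q_*$.

**Step 3: The normal derivative.** On a small ball $\mathcal B$ about $q_*$ in $W_0^{1,4}(D)$, the eigenvalue $\lambda(q)$ near zero and its eigenfunction $e(q)\in W^{2,4}\subset C^1(\overline D)$ are analytic in $q$. We normalize by $\langle e(q),\phi_1\rangle=1$. We claim that $q\mapsto\partial_ye(q)(z_0)$ is not identically zero, for some interior point $z_0$ of the bottom side.

We may assume that $\partial_ye_*$ vanishes on that side, since otherwise there is nothing to prove. The function $\psi=A^{-1}e_*$ solves a fourth-order elliptic equation with analytic coefficients. If $\partial_y\psi$ also vanished on that side, all its Cauchy data would vanish, and Holmgren's theorem would give $\psi=0$. So choose $z_0$ with $\partial_y\psi(z_0)\ne0$.

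Take $\Theta\in C_c^\infty(\{y>0\})$, and put
$$\Theta_r(z)=\Theta\bigl((z-z_0)/r\bigr),\qquad v_r=A^{-1}B(e_*,\Theta_r)=A^{-1}\nabla\cdot(\Theta_r\nabla^\perp\psi).$$
As $r\to0$, both $v_r$ and $A^{-1}\Theta_r$ tend to zero in $W^{1,4}$. Let $(\dot\lambda,\dot e)$ be the derivative of $(\lambda,e)$ at $q_*$ in the direction $\Theta_r$. Then
$$L_{q_*}(\dot e+v_r)-\dot\lambda e_*=(L_{q_*}-A)v_r-B(\Theta_r,e_*)\longrightarrow0\quad\text{in }L^4,$$
and $\langle\dot e+v_r,\phi_1\rangle\to0$. Since the eigenvalue is algebraically simple, $\dot e+v_r\to0$ in $W^{2,4}$.

On the other hand, the Poisson kernel at $z_0$ is $y/(\pi|z-z_0|^2)$ plus a function smooth near $z_0$. Hence
$$\partial_yv_r(z_0)\longrightarrow-\partial_y\psi(z_0)\int\Theta\;\partial_x\frac{y}{\pi|z|^2}\,dz .$$
This limit is nonzero for suitable $\Theta$. Then $\partial_y\dot e(z_0)\ne0$ for small $r$, which proves the claim.

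By analyticity, $\partial_ye(q)(z_0)\ne0$ on an open dense subset of $\mathcal B$. Choose $q\in C_c^\infty(D)$ in the intersection of this subset with $\mathcal O$, and change the sign of $e$ if necessary. ∎

### 4.3 Attaching the cavities

The scaling $\omega\mapsto d^{-2}\omega(t/d^2,z/d)$ multiplies all eigenvalues by $d^{-2}$. Fix $d\le1/10$ so small that, after scaling, the negative eigenvalue of $L_q$ is $-\sigma_0\le-10$, and all other eigenvalues of $L_q$ and $L_p$ have real part at least $10$.

Translate the scaled rectangle so that $z_0=(0,\pi/2+d)$. Call it $D^+$, and let $D^-$ be its reflection in the $x$-axis. Put
$$\Omega_0=\Pi\cup D^+\cup D^-,\qquad Y_0=y\ \text{ on }\Pi,\qquad Y_0=\pm\pi/2\ \text{ on }D^\pm .$$
From now on, *even* and *odd* refer to the variable $y$. Extend $q$, $p$ and the connecting orbit to odd functions on $\Omega_0$ which vanish on $\Pi$. Denote the extensions by $q$, $p_0$ and $\gamma_0$.

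Mark the eight corners of $D^\pm$ and the four endpoints of the segments $\{0\}\times\pm[\pi/2,\pi/2+d]$. Let $N_\varepsilon$ be the closed $\varepsilon$-neighborhood of these points and segments. For small $\varepsilon$ choose a channel $\Omega_\varepsilon$, symmetric in $y$, with
$$\Omega_\varepsilon\setminus N_\varepsilon=\Omega_0\setminus N_\varepsilon .$$
That is, round the corners and join each cavity to $\Pi$ by a thin tube. Thin connections are a classical way of constructing prescribed dynamics; see [HV].

Objects defined on $\Omega_\varepsilon$ carry the index $\varepsilon\ge0$. We choose the forcing
$$g_\varepsilon=-\Delta q+\{cY_\varepsilon+A_\varepsilon^{-1}q,\,q\}\in C_c^\infty(\Omega_\varepsilon), \tag{4.6}$$
so that $q$ is a steady state for every $\varepsilon$. Since $g_\varepsilon$ is odd, the semigroup preserves odd functions, and linearizations at odd states preserve parity.

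We extend functions by zero, and regard $S_\varepsilon(t)$ as a map of $L^2(\mathbb R^2)$ by first restricting to $\Omega_\varepsilon$.

As in the stability theory of travelling waves [PW], we use exponential weights. Fix a smooth function $\xi(x)$ with $0\le\xi'\le1$, $\xi=0$ on $[-1,1]$, and $\xi'=1$ for $|x|\ge2$. Put $k_0=\sigma_0+3$, assume $c\ge8k_0$, and define
$$\rho_k=e^{k\xi(x)/c},\qquad\|w\|_k=\|\rho_kw\|\qquad(|k|\le k_0).$$
By (4.1) and an energy estimate,
$$\|\rho_kA^{-1}w\|_\infty+\|\nabla A^{-1}w\|_k\le C\|w\|_k. \tag{4.7}$$
Together with (4.2) and Gronwall's lemma, this shows that linearized solutions satisfy
$$\sup_{t\le T}\|w(t)\|_k^2+\int_0^T\|\nabla w\|_k^2\,dt\le C\|w(0)\|_k^2. \tag{4.8}$$
The constant is uniform in $\varepsilon$ when $\omega(0)$ and $g_\varepsilon$ are bounded in $L^2$. The same estimate for differences shows that $DS_\varepsilon(T)(\omega(0))$ depends continuously on $\omega(0)\in L^2$ in the operator norm of $\|\cdot\|_k$.

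**Lemma 4.1.** *As $\delta\to0$, uniformly in $0\le\varepsilon\le\delta$,*
$$\sup_{z\in N_\delta}\int\mathcal G_\varepsilon(z,z')\,dz'+\sup_z\int|\mathcal G_\varepsilon-\mathcal G_0|(z,z')\,dz'+\sup_{\Omega_0\setminus N_\varepsilon}|Y_\varepsilon-Y_0|\longrightarrow0 .$$

*Proof.* Every point of $N_\delta$ lies within $3\delta$ of a segment of fixed length which is disjoint from $\Omega_\varepsilon$. The function $\tau_\varepsilon=\int\mathcal G_\varepsilon(\cdot,z')\,dz'$ is bounded by $2$ and solves $-\Delta\tau_\varepsilon=1$ with zero boundary values. Beurling's harmonic measure estimate therefore shows that $\tau_\varepsilon$ tends to zero on $N_\delta$. The same holds for $\pi/2\mp Y_\varepsilon$ on the upper and lower halves of $N_\delta$ respectively.

Let $\mathcal G'$ and $\tau'$ correspond to $\Omega_0\setminus N_\varepsilon$. Then $\mathcal G'\le\mathcal G_\varepsilon$ and $\mathcal G'\le\mathcal G_0$. The maximum principle gives $\tau_\varepsilon-\tau'\le\sup_{N_\varepsilon}\tau_\varepsilon$, and likewise for $\tau_0$. This controls the second term. The maximum principle for $Y_\varepsilon-Y_0$ controls the third. ∎

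We record the consequences for fixed $c$ as $\varepsilon\to0$. By Schur's test, $A_\varepsilon^{-1}\to A_0^{-1}$ in norm. Hence $A_\varepsilon\ge1-o(1)$, and $A_\varepsilon\ge4-o(1)$ on odd functions. Estimates for harmonic functions give $g_\varepsilon\to g_0$ in $L^2$, and $\partial_yY_\varepsilon\to1$ uniformly on $|x|\ge1$. Note that $g_0$ does not depend on $c$.

**Lemma 4.2.** *Fix $c$ and $T>0$. As $\varepsilon\to0$, uniformly for $\omega(0)$ in bounded subsets of $L^2(\mathbb R^2)$,*
$$S_\varepsilon(T)\omega(0)\to S_0(T)\omega(0),\qquad DS_\varepsilon(T)(\omega(0))\to DS_0(T)(\omega(0)).$$
*The first convergence is in $L^2$. The second is in the operator norms of $\|\cdot\|_0$ and $\|\cdot\|_{-2}$.*

*Proof.* Fix a small $\delta$. On $\Omega_0$ let $\theta=\max(0,1+\delta\log(r/\delta))$ at distance $r\le\delta$ from a marked point, and $\theta=1$ elsewhere. Put $\theta=0$ outside $\Omega_0$.

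For $\varepsilon<\frac12\delta e^{-1/\delta}$, multiplication by $\theta$ maps each of $H^1_0(\Omega_\varepsilon)$ and $H_0^1(\Omega_0)$ into the other. Every circle about a marked point on which $\nabla\theta\ne0$ meets the complement of the domain. Poincaré's inequality on these circles, and in $N_\delta$, gives
$$\|\varphi\nabla\theta\|+\|\varphi\|_{L^2(N_\delta)}\le C\delta\|\nabla\varphi\|_{L^2(|x|<1)} \tag{4.9}$$
for $\varphi$ in either space.

Below, $k\in\{0,-2\}$, and $o(1)$ denotes quantities which tend to zero with $\delta$, uniformly for $\varepsilon$ as above. Interpolating between Lemma 4.1 and (4.1) gives
$$\|\rho_k(A_\varepsilon^{-1}w-A_0^{-1}(\theta w))\|_\infty+\|A_\varepsilon^{-1}w\|_{L^\infty(N_\delta)}\le o(1)\|w\|_k. \tag{4.10}$$

Let $\omega$ be the solution on $\Omega_\varepsilon$, and let $\omega^0$ be the solution on $\Omega_0$ with data $\theta\omega(0)$. Denote their total stream functions by $\Psi$ and $\Psi^0$, and put $v=\theta\omega-\omega^0$. For $\varphi\in H_0^1(\Omega_0)$, test the first equation with $\theta\varphi$ and the second with $\varphi$. The terms containing $\nabla\theta$ are controlled by (4.9), and we obtain
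$$\langle\partial_tv+A_0v+\{\Psi^0,v\},\varphi\rangle=\int(\Psi^0-\Psi)\{\theta\omega,\varphi\}+o(1)\bigl(1+\|\nabla\omega\|\bigr)\|\nabla\varphi\| .$$
On the support of $\theta$ we have $|\Psi-\Psi^0|\le o(1)+C\|v\|$. Taking $\varphi=v$ and applying Gronwall's lemma gives
$$\sup_{t\le T}\|v\|^2+\int_0^T\|\nabla v\|^2\,dt=o(1). \tag{4.11}$$

Now let $w,w^0$ be the linearized solutions along $\omega,\omega^0$, with $\|w(0)\|_k\le1$ and $w^0(0)=\theta w(0)$. Put $\tilde v=\theta w-w^0$, $\psi=A_\varepsilon^{-1}w$ and $\psi^0=A_0^{-1}w^0$. Apart from terms containing $\nabla\theta$, the right side of the corresponding equation for $\tilde v$ is
$$\int(\Psi^0-\Psi)\{\theta w,\varphi\}+\int(\psi^0-\psi)\{\theta\omega,\varphi\}-\int\psi^0\{v,\varphi\}.$$
By (4.7)–(4.11), the full right side is bounded by
$$\Bigl(o(1)\bigl(\|\nabla w\|_k+\|\nabla\omega\|\bigr)+C\|\nabla\omega\|\,\|\tilde v\|_k+C\|\nabla v\|\Bigr)\|\nabla\varphi\|_{-k}.$$
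Taking $\varphi=\rho_k^2\tilde v$ gives $\|\tilde v(T)\|_k=o(1)$.

It remains to estimate $u=(1-\theta)w$. Test the equation for $w$ with $(1-\theta)^2w$. By (4.9) and (4.10),
$$\frac d{dt}\|u\|^2+\frac1{C\delta^2}\|u\|^2\le o(1)\bigl(\|\nabla w\|_k^2+\|\nabla\omega\|^2\bigr).$$
Thus $\|u(T)\|=o(1)$. The same argument applies to $(1-\theta)\omega$, because $(1-\theta)g_\varepsilon=0$.

We have shown that $S_\varepsilon(T)$ is $o(1)$-close, in the stated senses, to $\omega(0)\mapsto S_0(T)(\theta\omega(0))$. This includes the case $\varepsilon=0$, and the lemma follows. ∎

**Lemma 4.3.** *Let $c$ be sufficiently large, and then let $\varepsilon$ be sufficiently small. Let $U$ be the velocity of a solution on the attractor, and suppose $\partial_tv+A_\varepsilon v+U\cdot\nabla v=r$. Then, for $|k|\le k_0$ and $s\le t$,*
$$\|v(t)\|_k\le e^{\alpha(t-s)}\|v(s)\|_k+\int_s^te^{\alpha(t-t')}\|r(t')\|_k\,dt',\qquad\alpha=k_+-0.9,$$
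*where $k_+=\max(k,0)$. If $v$ is odd one may take $\alpha=k_+-3.9$. The same estimates hold with $\xi$ replaced by $\max(-n,\min(\xi,n))$.*

*Proof.* Put $u=\rho_kv$ and $\eta=k/c$. Then
$$\frac12\frac d{dt}\|u\|^2+\|\nabla u\|^2=\int\bigl(\eta^2\xi'^2+k\xi'\partial_yY_\varepsilon+\eta\xi'\partial_yA_\varepsilon^{-1}\omega\bigr)u^2+\langle\rho_kr,u\rangle .$$
We have $k\xi'\partial_yY_\varepsilon\le k_++o(1)$ as $\varepsilon\to0$. By (4.3), $\|\omega\|\le2\|g_0\|+1$ on the attractor. After integration by parts in $y$, the third term is therefore at most $C|\eta|\|\nabla u\|^2$, with $C$ independent of $c$. The result follows from the lower bounds on $A_\varepsilon$. ∎

The truncated weights allow us to let $s\to-\infty$ in this estimate whenever $e^{-\alpha s}\|v(s)\|\to0$, without knowing beforehand that $\|v(t)\|_k$ is finite.

**Proposition 4.3.** *Fix $c$ as in Lemma 4.3. For all small $\varepsilon$, the system on $\Omega_\varepsilon$ has the following properties.*

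1. *The operator $L_q$ has a real even eigenfunction $e$ with eigenvalue $-\sigma$, where $|\sigma-\sigma_0|<1$, and $\|e^{-tL_q}\|\le Ce^{(\sigma+1)t}$. Moreover $e>0$ for $x>1$.*
2. *There is an odd steady state $p$ with $\|e^{-tL_p}w\|\le Ce^{-t/2}\|w\|$ and $\|e^{-tL_p}w\|_{-2}\le Ce^{-11t/4}\|w\|_{-2}$.*
3. *There is an odd solution $\gamma$, defined on $\mathbb R$, with $\|\gamma(t)-q\|\le Ce^{9t}$ for $t\le0$ and $\|\gamma(t)-p\|\le Ce^{-3t}$ for $t\ge0$.*

*Proof.* On $\Omega_0$ the three components are uncoupled, and the linearization on $\Pi$ is $\partial_t-\Delta+c\partial_x$. In the norm $\|e^{\eta x}\cdot\|$ its semigroup is bounded by $e^{\Lambda(\eta)t}$, where
$$\Lambda(\eta)=\eta^2+c\eta-1. \tag{4.12}$$
On odd functions the exponent is $\Lambda(\eta)-3$.

Thus, on $\Omega_0$, the linearization at $p_0$ decays at rate $1$ in general, at rate $4$ on odd functions, and at rate $3-4/c^2$ in $\|\cdot\|_{-2}$. At $q$, the time-one map has the multiplier $e^{\sigma_0}$ once in each parity, and the rest of its spectrum lies in $\{|\lambda|\le e^{-1}\}$.

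We now apply Lemma 4.2. The attracting fixed point $p_0$ continues to an odd fixed point $p\to p_0$, which attracts a ball about $p_0$ whose radius is independent of $\varepsilon$. By local uniqueness, $p$ is a steady state. Convergence of the derivatives gives property 2, the spectral assertions in property 1, and a linear decay rate greater than $3$ at $p$ on odd functions.

In the odd subspace, the local unstable manifold of $q$ converges to that of the limit system. The limit manifold contains a point of $\gamma_0$, whose orbit enters the above ball in finite time. The same is then true of a nearby point on the perturbed manifold. This gives property 3.

It remains to prove positivity. Normalize $e$ so that it converges in $L^2$ to the even extension of the eigenfunction in Proposition 4.2. Choose a half-disc in $D^+$ centered at $z_0$, whose closure avoids $\operatorname{supp}q$, and on whose closure the limit eigenfunction has positive $y$-derivative. Outside $\operatorname{supp}q$,
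$$\sigma e-\Delta e+U_q\cdot\nabla e=0, \tag{4.13}$$
where $U_q$ is the velocity of $q$. Near the semicircular arc, $U_q$ is bounded in every $C^m$, uniformly in $\varepsilon$. Elliptic estimates therefore give $C^1$ convergence of $e$ there, up to the wall. So $e>0$ on the open arc and on its mirror image.

These two arcs cut the cavities off from a region which contains both ends of the channel, and (4.13) holds throughout this region. Testing with the negative part of $e$ shows that $e\ge0$ there. The strong maximum principle gives $e>0$. ∎

### 4.4 The wake and the proof of Theorem 2.2

Fix $c$ and $\varepsilon$ as above and drop the index $\varepsilon$. The function $g$ in (4.6) has integral zero, so $g=\operatorname{curl}f$ for some $f\in C_c^\infty(\Omega;\mathbb R^2)$. Part 1 of Theorem 2.2 is Proposition 4.1. We prove part 2 by verifying the hypotheses of Theorem 2.1.

**Step 1: Localization of the connecting orbit.** Apply the odd case of Lemma 4.3 to $\gamma$, with $k=\pm3$ and $s\to-\infty$. This bounds $\|\gamma(t)\|_{\pm3}$ uniformly in $t$. By parabolic regularity, $\gamma$ is also bounded in every $H^m$. Local parabolic and elliptic estimates, with (4.7), give
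$$|\gamma|+|\nabla\gamma|+|\nabla A^{-1}\gamma|\le Ce^{-3|x|/c}\qquad(t\in\mathbb R). \tag{4.14}$$
Consequently
$$\|B(w,\gamma)\|_k\le C\|w\|_{k'}\qquad\text{if }|k-k'|\le3. \tag{4.15}$$
For $t\le0$, Sobolev interpolation and Proposition 4.3(3) bound $\nabla(\gamma-q)$ and $\nabla A^{-1}(\gamma-q)$ pointwise by $Ce^{6t}$. Taking a geometric mean with (4.14), we get
$$|\nabla(\gamma-q)|+|\nabla A^{-1}(\gamma-q)|\le Ce^{2t}e^{-2|x|/c}\qquad(t\le0). \tag{4.16}$$

**Step 2: A tangent vector to the attractor.** We seek a solution of $\partial_tw+L_\gamma w=0$ of the form $w=e^{\sigma t}e+\tilde w$, with
$$\tilde w(t)=-\int_{-\infty}^te^{-(t-s)L_q}\,(L_{\gamma(s)}-L_q)\bigl(e^{\sigma s}e+\tilde w(s)\bigr)\,ds .$$
We have $\|L_{\gamma(s)}-L_q\|_{V\to H}\le Ce^{2s}$ and $\|e^{-tL_q}\|_{H\to V}\le C(1+t^{-1/2})e^{(\sigma+1)t}$. For sufficiently negative $t_0$, the right side is therefore a contraction in the norm $\sup_{t\le t_0}e^{-(\sigma+2)t}\|\tilde w(t)\|_V$. Continue the resulting solution $w$ to all times.

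Since $w(t)\to0$ as $t\to-\infty$, it is tangent to the unstable manifold of $q$. This manifold is smooth near $q$ and lies in $\mathcal A$. Pushing a curve in it forward, we obtain a $C^2$ curve $\Gamma$ in $\mathcal A$ with $\Gamma(0)=\gamma(0)$ and $\Gamma'(0)=w(0)$.

Apply Lemma 4.3 to $e^{\sigma t}e$, with velocity $U_q$ and the compactly supported source $-e^{\sigma t}B(e,q)$. Together with elliptic regularity, this gives
$$\|e\|_k+\|\nabla e\|_k<\infty\qquad(|k|\le\sigma).$$
The function $\tilde w$ solves the equation of Lemma 4.3 with the velocity $U_\gamma$ of $\gamma$ and the source
$$-B(\tilde w,\gamma)-e^{\sigma t}\bigl(B(\gamma-q,e)+B(e,\gamma-q)\bigr).$$
By (4.16), the second term is $O(e^{(\sigma+2)t})$ in $\|\cdot\|_k$ for $|k|\le\sigma+2$. Starting from $k=0$ and using (4.15) finitely many times, we obtain
$$\|\tilde w(t)\|_k\le Ce^{(\sigma+2)t}\qquad(t\le0,\ |k|\le\sigma+2). \tag{4.17}$$

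**Step 3: Upper bounds for positive times.** Since $\gamma(t)\to p$, Proposition 4.3(2) and the continuity of $DS(T)$ in the weighted norm give $\|w(t)\|_{-2}\le Ce^{-5t/2}$.

Lemma 4.3 and (4.15) then give $\|w(t)\|_k\le Ce^{(k-0.9)t}$ for $0\le k\le1$. Induction in unit steps extends this to $0\le k\le\sigma$. Interpolating for $-2\le k\le0$ and using local parabolic estimates, we find
$$\|w(t)\|_k+\|\nabla w(t)\|_k\le Ce^{(k-1/2)t}\qquad(t\ge0,\ -2\le k\le\sigma). \tag{4.18}$$

Let $\chi(x)\ge0$ be smooth, equal to $0$ for $x\le2$ and to $1$ for $x\ge3$. Then $v=\chi w$ solves $\partial_tv-\Delta v+c\partial_xv=r$ in $\Pi$, where
$$r=-\chi\,(U_\gamma-(c,0))\cdot\nabla w-\chi B(w,\gamma)-2\chi'\partial_xw+(c\chi'-\chi'')w .$$
Separation of variables gives $\nabla(Y-y)=O(e^{-x})$. Hence (4.14), (4.15) and (4.18) yield
$$\|r(t)\|_k\le Ce^{(k-5/2)t}\qquad(0\le k\le\sigma+2). \tag{4.19}$$
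For $k<0$ we have $\|r\|_k\le\|r\|_0$.

Estimate $v$ by Duhamel's formula and (4.12), and estimate $(1-\chi)w$ by (4.18) with $k=-2$. This gives
$$\|e^{\eta x}w(t)\|\le Ce^{\Lambda(\eta)t}\qquad(t\ge0,\ |\eta|\le1/c). \tag{4.20}$$

**Step 4: The wake does not vanish.** Let $\zeta_*>0$ solve $\Lambda(\zeta_*)=\sigma$, so that $c\zeta_*<\sigma+1$. For $x>1$ put $m(x)=\int e(x,y)\cos y\,dy>0$. We first show that
$$m(x)\sim C_*e^{-\zeta_*x}\quad\text{as }x\to\infty,\qquad C_*>0. \tag{4.21}$$
Write $U_q-(c,0)=(u_1,u_2)$. For $x>1$ its stream function is bounded, harmonic and zero on the walls. Thus $|u_1|\le Ce^{-x}$ and $|u_2|\le Ce^{-x}\cos y$. Multiplying (4.13) by $\cos y$ and integrating in $y$ gives
$$m''-cm'-(1+\sigma)m=(\alpha_1m)'+\alpha_2m,$$
where $\alpha_1m=\int u_1e\cos y\,dy$ and $\alpha_2m=\int u_2e\sin y\,dy$. Because $e>0$, both $\alpha_1$ and $\alpha_2$ are $O(e^{-x})$.

The pair $(m,m'-\alpha_1m)$ thus solves an integrable perturbation of a constant system with exponents $-\zeta_*$ and $c+\zeta_*$. Since $m$ is positive and square integrable, Levinson's theorem gives (4.21).

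For complex $\zeta$ define
$$W(t,\zeta)=\int_\Pi v(t)\,e^{\zeta x}\cos y,\qquad a(\zeta)=W(0,\zeta)+\int_0^\infty e^{-\Lambda(\zeta)t}\int_\Pi r(t)\,e^{\zeta x}\cos y\;dt .$$
Let $k=c\operatorname{Re}\zeta\in(-\frac12,\sigma+\frac32)$ and $|\operatorname{Im}\zeta|<\frac12$. By (4.19), the inner integral is bounded by $C\|r\|_{k+1/2}\le Ce^{(k-2)t}$. Also $\operatorname{Re}\Lambda(\zeta)\ge k-\frac54$. The time integrand is therefore $O(e^{-3t/4})$, and the time integral is holomorphic in this rectangle, which contains $\zeta_*$.

By (4.17), the contribution of $\tilde w(0)$ to $W(0,\zeta)$ is holomorphic in the same rectangle. The remaining term is $\int\chi\,m\,e^{\zeta x}dx$. By (4.21), it is holomorphic for $\operatorname{Re}\zeta<\zeta_*$ and tends to $+\infty$ as $\zeta\uparrow\zeta_*$.

Hence $a$ is not identically zero, and it vanishes to some finite order $n\ge0$ at $\zeta=0$. For real $\tau$ with $|\tau|<\frac12$, the equation for $v$ gives
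$$W(t,i\tau)=e^{-(1+\tau^2)t+ic\tau t}\bigl(a(i\tau)+O(e^{-3t/4})\bigr).$$
Test $w(t)$ against
$$\chi(x)\cos y\int_{|\tau|<1/2}\overline{W(t,i\tau)}\,e^{i\tau x}\,d\tau .$$
By Plancherel's theorem, for large $t$,
$$\|A^{-1/2}w(t)\|^2\ge\frac1C\int_{|\tau|<1/2}|W(t,i\tau)|^2\,d\tau\ge\frac1C\,e^{-2t}\,t^{-n-1/2}. \tag{4.22}$$

**Step 5: Separation of the packets.** Let $|\cdot|$ be either the norm of $H$ or the energy norm. Take $t\in[T,2T]$ and use (4.20) with $\eta=\pm T^{-1/2}$. This gives $\|e^{\eta(x-ct)}w(t)\|\le Ce^{-t}$. Therefore the part of $w(t)$ outside the region
$$I_t=\{|x-ct|\le cT^{2/3}/4\}$$
has $L^2$ norm at most $Ce^{-t}\exp(-cT^{1/6}/4)$. By (4.22), this is $o(|w(t)|)$ as $T\to\infty$.

Suppose $t,t'\in[T,2T]$ and $|t-t'|\ge T^{2/3}$. Choose $b(x)\in[0,1]$ with $|b'|\le1/2$, equal to $1$ on $I_t$ and to $0$ on $I_{t'}$. Multiplication by $b$ has norm at most $2$ on $H$ and on $V$, and hence, by duality, in the energy norm. Thus
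$$\left|\frac{w(t)}{|w(t)|}-\frac{w(t')}{|w(t')|}\right|\ge\frac12\left|\frac{b\,w(t)}{|w(t)|}-\frac{b\,w(t')}{|w(t')|}\right|\ge\frac12-o(1).$$

Together with Proposition 4.3 and (4.22), this verifies the hypotheses of Theorem 2.1 with $\beta=3$, $\lambda=5/4$, $a=2/3$ and $\delta=1/3$. Theorem 2.2 follows. ∎

## Appendix: the bifurcation function is not always monotone

We return to the rectangle $D$ and the notation of Section 4.2. We do not know the bifurcation coefficients at $q_*$, so we must exclude a completely degenerate bifurcation. For this we perturb the force by three rapidly oscillating waves. Their mean stress depends on the local large-scale velocity. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem [FSS]; the formula needed here is derived below.

**Lemma A.1.** *Let $h$ be defined by (4.5). For every small $\delta>0$ there is $g$ with $\|g-g_*\|<\delta$ such that $h(\cdot,g)$ is not monotone on $[-\delta,\delta]$.*

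*Proof.* Suppose that $h(\cdot,g)$ is monotone on $[-\delta,\delta]$ for all such $g$.

**Step 1: A two-dimensional space of functions.** Put $h^0(g)=h(0,g)$ and $h^1(g)=\partial_sh(0,g)$. Both vanish at $g_*$. The derivative of $(h^0,h^1)$ in the direction $\phi_1$ is $(-1,0)$. Along $g=F(q_R)$, formula (4.4) gives
$$h^0=0,\qquad h^1=\frac{1-\mu(R)}{\langle K^{-1}\zeta_R,\phi_1\rangle},$$
and $h^1$ has a simple zero at $R_*$. Thus $(h^0,h^1)$ is a submersion near $g_*$.

Suppose $h^0(g)=h^1(g)=0$ but $h(s_1,g)\ne0$, for some $g$ near $g_*$ and some $|s_1|\le\delta$. A small change of $g$ then gives $h^1$ the sign opposite to that of $h(s_1,g)/s_1$, which contradicts monotonicity. So $h(\cdot,g)$ vanishes identically wherever $h^0=h^1=0$. By Hadamard's lemma,
$$h(s,g)=h^0(g)\,m_0(s,g)+h^1(g)\,m_1(s,g) \tag{A.1}$$
with smooth $m_0,m_1$.

In particular $\omega_s=\omega(s,g_*)$ is a curve of steady states for the force $g_*$. Let $U_s$ be its velocity. Define $G_s$ by $D_gh(s,g_*)r=-\langle G_s,r\rangle$. It spans the kernel of the adjoint of $L_{\omega_s}$, so it is smooth in $D$.

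Write $m_j(s)=m_j(s,g_*)$, and let $\mathcal M\subset C[-\delta,\delta]$ be the complex span of $m_0$ and $m_1$. Differentiating (A.1) gives
$$G_s=m_0(s)G_0+m_1(s)G',\qquad G'=\partial_sG_s|_{s=0}. \tag{A.2}$$
Since $G_0$ and $G'$ are independent, $m_0=1+O(s^2)$ and $m_1=s+O(s^2)$.

Identify vectors in $\mathbb R^2$ with complex numbers, and put
$$\Xi_s=\partial_x\partial_yG_s-\tfrac i2(\partial_x^2-\partial_y^2)G_s .$$
We claim that
$$s\longmapsto\overline{\Xi_s(z)}\,U_s(z)\quad\text{belongs to }\mathcal M\text{ for every }z\in D. \tag{A.3}$$

**Step 2: Three oscillating waves.** Take nonzero vectors with $k_1+k_2+k_3=0$, and a real function $\alpha\in C_c^\infty(D)$. Put $r_j=A(\alpha e^{ink_j\cdot z})$, where $n$ is large.

Let $v_j$ and $v_{jl}$ be the first and second derivatives of $\omega(s,\cdot)$ at $g_*$ in the directions $r_j,r_l$, extended complex multilinearly. Define $h_j$, $h_{jl}$ and $h_{123}$ likewise. Put $\tilde B(v,w)=B(v,w)+B(w,v)$ and $\mathcal R_s=D_g\omega(s,g_*)$. Differentiating (4.5) gives
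$$v_j=\mathcal R_sr_j,\qquad v_{jl}=-\mathcal R_s\tilde B(v_j,v_l),$$
$$h_j=-\langle G_s,r_j\rangle,\qquad h_{jl}=\langle G_s,\tilde B(v_j,v_l)\rangle,\qquad h_{123}=\sum_{\rm cyc}\langle G_s,\tilde B(v_1,v_{23})\rangle .$$

On waves $be^{ink\cdot z}$ with $b\in C_c^\infty(D)$ and $k\neq0$, we have $L_{\omega_s}=A+in\,k\cdot U_s+O(1)$, and the leading term of $A$ is $n^2|k|^2$. Solving order by order shows that $A^{-1}$ and $\mathcal R_s$ map such waves to asymptotic series of waves with the same phase. The amplitudes are smooth in $(s,z)$ and supported in $\operatorname{supp}b$. The remainders are of arbitrarily high order, because both operators are bounded from $H$ to $D(A)$ and the waves are orthogonal to $\phi_1$ up to $O(n^{-\infty})$. To first relative order, $\mathcal R_s$ differs from $A^{-1}$ by the factor
$$1-\frac{i\,k\cdot U_s}{n|k|^2}. \tag{A.4}$$

Since $k_j\ne0$ and $k_j+k_l\ne0$, the quantities $h_j$, $h_{jl}$ and their $s$-derivatives are $O(n^{-\infty})$. The derivatives of $m_0,m_1$ in the directions $r_j$ grow at most polynomially in $n$. Hence (A.1) gives
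$$\operatorname{dist}(h_{123},\mathcal M)=O(n^{-\infty}). \tag{A.5}$$

We now compute $h_{123}$. Put $\tau_j=k_j\cdot U_s/|k_j|^2$ and $k^\perp=(k_y,-k_x)$. The number $b_0=k_2^\perp\cdot k_3$ is invariant under cyclic permutations. To leading order,
$$\tilde B(v_2,v_3)=-b_0\bigl(|k_2|^{-2}-|k_3|^{-2}\bigr)v_2v_3 .$$
For a compactly supported divergence-free field $u$,
$$\int G\,u\cdot\nabla\operatorname{curl}u=\int(G_{xx}-G_{yy})u_1u_2+G_{xy}(u_2^2-u_1^2).$$
For $G=G_s$, the quadratic form on the right takes the value $\operatorname{Re}(\overline{\Xi_s}k^2)$ at $u=k^\perp$. The leading term of $\langle G_s,\tilde B(v_1,v_{23})\rangle$ is therefore
$$2b_0b_1n^{-4}\int\alpha^3\operatorname{Re}(\overline{\Xi_s}k_1^2),\qquad b_1=\bigl(|k_2|^{-2}-|k_3|^{-2}\bigr)|k_1|^{-6}.$$
Define $b_2,b_3$ cyclically.

The four factors (A.4) in this term have wave vectors $k_1,k_2,k_3,-k_1$. Their product is $1-i(\tau_2+\tau_3)/n+O(n^{-2})$. Let $\ell_n(G_s)$ be the expression for $h_{123}$ with every $\mathcal R_s$ replaced by $A^{-1}$. Then
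$$h_{123}=\ell_n(G_s)-2ib_0n^{-5}\int\alpha^3\sum_{\rm cyc}b_1\operatorname{Re}(\overline{\Xi_s}k_1^2)\,(\tau_2+\tau_3)+O(n^{-6}). \tag{A.6}$$
The functional $\ell_n$ is linear and independent of $s$, so $\ell_n(G_s)\in\mathcal M$ by (A.2).

Choose $k_1=e^{i\vartheta}$ and $k_2=e^{i(\vartheta+\pi/4)}$. Then $b_0\ne0$, $b_1=-b_2\ne0$, $b_3=0$ and $k_2^4=-k_1^4$. With $Q=k_1k_2k_3$ we have $\tau_2+\tau_3=-\operatorname{Re}(U_sk_1^2/Q)$, and cyclically. Using $2\operatorname{Re}z\operatorname{Re}z'=\operatorname{Re}(zz')+\operatorname{Re}(\bar zz')$, the sum in (A.6) becomes
$$-b_1\operatorname{Re}\bigl(\overline{\Xi_s}\,U_s\,k_1^4/Q\bigr).$$
Here $k_1^4/Q$ is a fixed nonzero multiple of $e^{i\vartheta}$.

Multiply (A.6) by $n^5$, let $n\to\infty$, and use (A.5). Since $\vartheta$ and $\alpha$ are arbitrary and $\mathcal M$ is closed, (A.3) follows.

**Step 3: The curve of steady states is a straight line.** The function $\Xi_0$ is not identically zero. Otherwise $G_0$ would be a quadratic polynomial vanishing on $\partial D$, hence zero. The functions $e_*$ and $E=\nabla^\perp A^{-1}e_*=\partial_sU_s|_{s=0}$ are real analytic and not identically zero. Choose a disc on whose closure none of $\Xi_0$, $e_*$, $E$ vanishes.

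By (A.2) and (A.3), on this disc and for small $s$,
$$U_s=U_0+\varphi E,\qquad\varphi=\frac{\tau}{1+\tau a(z)},\qquad\tau=\frac{m_1(s)}{m_0(s)},$$
where $a=\overline{\partial_s\Xi_s|_{s=0}}\big/\overline{\Xi_0}$ is smooth. The parameter $\tau$ ranges over an interval.

Recall that $2\partial_zU=\operatorname{div}U+i\operatorname{curl}U$. Incompressibility gives
$$\operatorname{Re}\left(\frac{\tau\,\partial_zE}{1+\tau a}-\frac{\tau^2E\,\partial_za}{(1+\tau a)^2}\right)=0 .$$
If $a(z)$ were not real, this rational function of $\tau$ and its conjugate could have poles only at distinct points, so neither could have a pole. That would force $\partial_zE=0$, contrary to $e_*\ne0$. Thus $a$ is real, and the same identity gives $E\cdot\nabla a=0$.

Since $\nabla\varphi=-\varphi^2\nabla a$, the vorticity is
$$\omega_s=q_*+\varphi e_*-\varphi^2Z,\qquad Z=a_xE_2-a_yE_1,\qquad|Z|=|\nabla a|\,|E| .$$
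At each point, $-\Delta\omega_s+U_s\cdot\nabla\omega_s-g_*$ is a polynomial in $\varphi$ which vanishes on an interval. Its coefficient of $\varphi^4$ is $6|\nabla a|^2Z$. Hence $a$ is constant on the disc, and $\varphi$ depends only on $s$.

Each $\omega_s$ is real analytic in $D$, by elliptic regularity. So $\omega_s=q_*+\varphi(s)e_*$ throughout $D$. The polynomial identity $F(q_*+te_*)=g_*$ then holds on an interval of $t$, and hence for all real $t$. This is impossible, because every steady state satisfies $\|\nabla\omega\|^2=\langle g_*,\omega\rangle$ and so lies in a fixed ball. ∎
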